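\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=2.5cm,right=2.5cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\JJ}{\mathsf{J}}
\newcommand{\DD}{\mathsf{D}}
\renewcommand{\d}{\mathrm{d}}

\title[Dimension-free stability for Pr\'ekopa--Leindler]{Dimension-free stability of the Pr\'ekopa--Leindler inequality: the exponent one third}
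\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability of the Pr\'ekopa--Leindler inequality with constants that do not depend on the dimension. Suppose that equality holds in $\R^n$ up to a factor $e^{\tau\delta n}$, where $\tau=\min(\lambda,1-\lambda)$, and that one of the three functions is log-concave, the other two being merely measurable. We prove that the $n$-th root of the best overlap between translates of the two inputs is at least $1-C\delta^{1/3}\log^{2/3}(e/\delta)$, with $C$ an absolute constant.

The same bound follows for the Brunn--Minkowski inequality with one convex set, and for the Wulff inequality on all sets of finite perimeter. For all three inequalities we show that the exponent $1/3$ is \emph{optimal}. Hence the square-root law, which holds in each fixed dimension and for pairs of convex bodies, is not the correct law in high dimension.
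\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability of the Pr\'ekopa--Leindler inequality in high dimension. Let $\lambda\in(0,1)$, and let $f,g,h:\R^n\to\R_+$ be integrable functions with
\begin{equation}\label{eq:PL}
h(\lambda x+(1-\lambda)y)\ge f(x)^\lambda g(y)^{1-\lambda}\qquad\forall\,x,y\in\R^n.
\end{equation}
The inequality states that $\int h\ge(\int f)^\lambda(\int g)^{1-\lambda}$. Equality forces $f$ and $g$ to agree, up to a translation and a constant factor, with a single log-concave function. For indicator functions one obtains the \emph{Brunn--Minkowski} inequality: $|\lambda A+(1-\lambda)B|\ge1$ whenever $|A|=|B|=1$. If $A$ is a convex body with support function $h_A$, then letting $\lambda\to0$ gives the \emph{Wulff} inequality
\[
P_A(B):=\int_{\partial^*B}h_A(\nu_B)\,\d\mathcal H^{n-1}\ge n .
\]

In a fixed dimension, the stability of these inequalities is now well understood. The optimal exponent $1/2$ was obtained for the Wulff inequality by Figalli, Maggi and Pratelli \cite{FMP}. For the Brunn--Minkowski inequality it is due to Barchiesi and Julin \cite{BJ} when one set is convex, and to Figalli, van Hintum and Tiba \cite{FvHT1} in general. For the Pr\'ekopa--Leindler inequality, after the works \cite{BB,BD,BFR}, Figalli and Ramos \cite{FR} found an exponent independent of $n$ and of $\tau=\min(\lambda,1-\lambda)$. They also proved the sharp estimate in the one-dimensional and radial cases when either $h$, or both $f$ and $g$, are log-concave. The exponent $1/2$ was then established in full generality in \cite{FvHT2}. If $\int f=\int g=1$, $\int h\le1+\varepsilon$ and one of $f,g$ is log-concave, the recent estimate of Machado and Ramos \cite{MR} reads
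\[
\inf_{x_0}\|f-g(\cdot+x_0)\|_1\le e^{Cn}\sqrt{\varepsilon/\tau}.
\]

In all of these results the \emph{constant} grows with the dimension, and they give no information on a set whose perimeter exceeds the optimal one by a fixed small percentage, once $n$ is large. Some growth is unavoidable for the $L^1$ distance. The boxes $[0,1+t]^{n/2}\times[0,1]^{n/2}$ and $[0,1]^{n/2}\times[0,1+t]^{n/2}$ have a Wulff deficit of order $t^2$, yet their translates share at most a fraction $(1+t)^{-n/2}$ of their volume. As in the Brunn--Minkowski inequality itself, it is the $n$-th root of the volume that one should look at.

For two \emph{convex} bodies, this is the subject of Dar's conjecture \cite{Dar}, proved in the plane by Xi and Leng \cite{XL} and in all dimensions in the recent preprint \cite{DarProof}. It implies that, if $|A|=|B|=1$ and $|A+B|^{1/n}\le2+\delta$, then
\begin{equation}\label{eq:dar}
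\sup_{x}|A\cap(B+x)|^{1/n}\ge1-\sqrt\delta .
\end{equation}
Dimension-free stability for convex bodies in transport distances was investigated by Eldan and Klartag \cite{EK} and by Eldan \cite{Eldan}.

Our aim is to find the dimension-free law when convexity is assumed for only one of the three objects. We measure the overlap of two functions by
\[
\Aff(f,g)=\sup_{x_0\in\R^n}\frac{\int\sqrt{f(x)g(x+x_0)}\,\d x}{(\int f)^{1/2}(\int g)^{1/2}},
\qquad\text{and we set}\qquad
\omega(\delta)=\delta^{1/3}\log^{2/3}(e/\delta).
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge1$ and $\lambda,\delta\in(0,1)$. Let $f,g,h:\R^n\to\R_+$ have positive finite integrals, and suppose that they satisfy \eqref{eq:PL} and
\begin{equation}\label{eq:deficit}
\int_{\R^n}h\le e^{\tau\delta n}\Big(\int_{\R^n}f\Big)^{\lambda}\Big(\int_{\R^n}g\Big)^{1-\lambda}.
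\end{equation}
If at least one of $f,g,h$ is log-concave, then
\[
\Aff(f,g)^{1/n}\ge e^{-C\omega(\delta)}\ge1-C\,\delta^{1/3}\log^{2/3}(e/\delta).
\]
\end{theorem}

For probability densities we have $(\int\sqrt{fg})^2\le2\int\min(f,g)$. Theorem \ref{thm:main} and \eqref{eq:PL} therefore give a point $x_0$ at which all three functions overlap:
\[
\int_{\R^n}\min\{f(x),\,g(x+x_0),\,h(x+(1-\lambda)x_0)\}\,\d x\ge\tfrac12e^{-2Cn\omega(\delta)}.
\]

\begin{remark}
The proof looks for random vectors $X\sim f$ and $Y\sim g$ such that the translation $Y-X$ carries little information about $X$. Say that $f$ is log-concave and isotropic. We add Gaussian noise to $X$ and $Y$ at a sequence of dyadic scales, and couple the two resulting chains by a triangular transport map. The deficit controls how much the difference of the chains changes at each scale. A change at a large scale may be large, but the chain forgets it quickly on its way down to $X$. As a result, after blurring $Y-X$ by a Gaussian of size $s$, the information it carries is at most $n\delta/s^2$, up to logarithms. We then show that the blurring costs at most $Cns$. The exponent $1/3$ comes from balancing these two terms.

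The one deep external input is the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL}, together with its special case for quadratic forms \cite{Letwin}. The coupling is a discrete version of the stochastic proofs of the Pr\'ekopa--Leindler inequality by Borell \cite{Borell} and Lehec \cite{Lehec}. Couplings of this type were used for stability questions in \cite{Eldan,EM}.
\end{remark}

For sets we obtain the following. Here $\co$ denotes the convex hull, and outer measure is used if a sum is not measurable.

\begin{theorem}\label{thm:sets}
Let $A,B\subset\R^n$ be measurable with $|A|=|B|=1$, and let $\delta\in(0,1/2)$. Assume one of the following:
\begin{enumerate}[(i)]
\item $A$ is convex and $|\lambda A+(1-\lambda)B|^{1/n}\le1+\tau\delta$ for some $\lambda\in(0,1)$;
\item $|\co(\lambda A+(1-\lambda)B)|^{1/n}\le1+\tau\delta$ for some $\lambda\in(0,1)$;
\item $A$ is a convex body, $B$ has finite perimeter, and $P_A(B)\le(1+\delta)n$.
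\end{enumerate}
Then, with an absolute constant $C$,
\[
\sup_x|A\cap(B+x)|^{1/n}\ge1-C\,\delta^{1/3}\log^{2/3}(e/\delta).
\]
In cases (i) and (ii), moreover, $B$ is covered, up to a set of measure at most $e^{-\tau\delta n}$, by at most $e^{Cn\omega(\delta)}$ translates of $A$.
\end{theorem}

In view of \eqref{eq:dar} and of the theory in fixed dimension, one might expect the cube root to be an artifact of the proof. Our last result shows that it is not.

\begin{theorem}\label{thm:sharp}
There are absolute constants $c,C>0$ such that, whenever $n\ge2$ and $C(\log n/n)^2\le\delta<1/2$, one can find a convex body $A\subset\R^n$ and a bounded set $B\subset\R^n$ of finite perimeter, with $|A|=|B|=1$, such that
\[
P_A(B)\le(1+\delta)n,\qquad|\co(\lambda A+(1-\lambda)B)|^{1/n}\le1+\tau\delta\quad\text{for all $\lambda$ with }\tau\ge e^{-c\sqrt\delta n},
\]
and yet
\[
\sup_x|A\cap(B+x)|^{1/n}\le1-c\,\delta^{1/3}.
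\]
\end{theorem}

\begin{remark}
The value $\lambda=1/2$ is always admissible in Theorem \ref{thm:sharp}. Thus Theorems \ref{thm:main} and \ref{thm:sets} are optimal up to the logarithm, even when two of the three functions are log-concave. This holds as soon as the usual deficit $\varepsilon=e^{\delta n/2}-1$ exceeds $C\log^2n/n$. In particular \eqref{eq:dar} fails, with any constant in front of $\sqrt\delta$, once one of the two sets is allowed to be non-convex. The example is built from a convex body all of whose shadows are large, an idea that goes back to Ball \cite{Ball}.

Two questions are left open here: whether the logarithm can be removed, and whether Theorem \ref{thm:main} holds when none of the three functions is log-concave.
\end{remark}

\section{Preliminaries}

\subsection{Notation}
The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $\gamma_t$ for the centered Gaussian density with covariance $t\,\Id$, and $f_t=f*\gamma_t$, with $f_0=f$. The letters $G,G',G_j$ denote standard Gaussian vectors. For a random matrix $P$ we set $\|P\|^2=\E\tr(P^TP)$.

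Let $\mathcal P$ be the class of bounded probability densities with finite second moment. If $X\sim f\in\mathcal P$, its entropy $\HH(X)=\HH(f)=-\int f\log f$ is finite. Mutual information is denoted by $\II(X;R)$. The conditional entropy $\HH(X|R)=\HH(X)-\II(X;R)$ is the average entropy of the conditional laws of $X$, so it does not change when a function of $R$ is added to $X$.

Besides the chain rule and the data processing inequality, we use three standard facts, also in their conditional versions.
\begin{enumerate}
\item[(I1)] If $\E e^{z\cdot\Xi}\le e^{v|z|^2/2}$ for all $z$, then $\E|\E[\Xi|R]|^2\le2v\,\II(\Xi;R)$. This follows from the Donsker--Varadhan inequality applied to linear functions.
\item[(I2)] If $G$ is independent of $(X,\xi)$, then $\II(X;\xi+sG)\le\E|\xi|^2/(2s^2)$.
\item[(I3)] If $G,G'$ are independent and $G\to G+G'\to R$ is a Markov chain, then $\II(G;R)\le\frac12\II(G+G';R)$. This is the decay of relative entropy along the Ornstein--Uhlenbeck semigroup \cite[Chapter 5]{BGL}.
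\end{enumerate}

\subsection{A distance modulo translations}
For $f,g\in\mathcal P$ we define, in the spirit of the entropic Ruzsa distance \cite{Tao},
\[
d(f,g)=\inf\Big\{\tfrac12\HH(X)+\tfrac12\HH(Y)-\HH(X\,|\,Y-X)\Big\},
\]
where the infimum is over all couplings of $X\sim f$ and $Y\sim g$. Since $\HH(X|Y-X)=\HH(Y|Y-X)$, this quantity is symmetric. It is also invariant under a common affine change of variables. For every coupling,
\begin{equation}\label{eq:d-upper}
d(f,g)\le\II(X;Y-X)+\tfrac12\big(\HH(g)-\HH(f)\big).
\end{equation}

\begin{proposition}\label{prop:d}
The function $d$ satisfies the triangle inequality, and $\Aff(f,g)\ge e^{-d(f,g)}$.
\end{proposition}

\begin{proof}
Given couplings $(X,Y)$ and $(Y,Z)$, make $X$ and $Z$ conditionally independent given $Y$. Put $U=Y-X$ and $U'=Z-Y$. Then $\II(Y;U,U')\le\II(Y;U)+\II(Y;U')$, and hence
\[
\HH(X|Z-X)\ge\HH(X|U,U')=\HH(Y|U,U')\ge\HH(X|U)+\HH(Y|U')-\HH(Y).
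\]
This gives the triangle inequality.

Next, take a coupling with $\HH(X|U)>-\infty$, and let $\rho_u$ be the density of $X$ given $U=u$. By Jensen's inequality,
\[
\log\Aff(f,g)\ge\int\rho_u(x)\log\frac{\sqrt{f(x)g(x+u)}}{\rho_u(x)}\,\d x .
\]
The average of the right-hand side over $u\sim U$ is $\HH(X|U)-\frac12\HH(X)-\frac12\HH(Y)$.
\end{proof}

\subsection{Transport maps and the Pr\'ekopa--Leindler inequality}
Let $p,q$ be probability densities on $\R^N$. The Knothe--Rosenblatt map $T$ pushes $p$ forward to $q$, its $i$-th component depends only on the first $i$ variables and is non-decreasing in the $i$-th one, and $p=q(T)\prod_i\partial_iT_i$ holds $p$-almost everywhere; see \cite{BKM}. Put $S=\lambda\,\mathrm{id}+(1-\lambda)T$. Integrating one variable at a time, from the last to the first, we find that
\begin{equation}\label{eq:cov}
\int_{\{p>0\}}F(S)\prod_i\partial_iS_i\le\int_{\R^N}F\qquad\text{for every Borel function }F\ge0 .
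\end{equation}
Changing $f,g,h$ on null sets, downwards for $f,g$ and upwards for $h$, we may take them to be Borel when applying \eqref{eq:cov}.

\begin{proposition}\label{prop:coupling}
Let $f,g\in\mathcal P$ and $h$ satisfy \eqref{eq:PL} and \eqref{eq:deficit}, with $\delta\in(0,1)$.
\begin{enumerate}[(a)]
\item Let $0=t_0<t_1<\dots<t_k$. Let $(X_j)_{j=0}^k$ and $(Y_j)_{j=0}^k$ be Brownian motions with initial laws $f$ and $g$, observed at the times $t_j$. They can be coupled so that each $Y_j$ is a function of $(X_j,\dots,X_k)$ and, with $U_j=Y_j-X_j$,
\begin{equation}\label{eq:energy}
\sum_{j=1}^k\frac{\E|U_j-U_{j-1}|^2}{t_j-t_{j-1}}\le4\delta n .
\end{equation}
\item For every $t\ge0$ we have $|\HH(f_t)-\HH(g_t)|\le6\sqrt\delta\,n$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\R^{n(k+1)}$ define $p(\mathbf x)=f(x_0)\prod_{j\ge1}\gamma_{t_j-t_{j-1}}(x_j-x_{j-1})$. Define $q$ and $F$ in the same way from $g$ and $h$. The identity $|\lambda a+(1-\lambda)b|^2=\lambda|a|^2+(1-\lambda)|b|^2-\lambda(1-\lambda)|a-b|^2$ and \eqref{eq:PL} give
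\[
F(\lambda\mathbf x+(1-\lambda)\mathbf y)\ge p(\mathbf x)^\lambda q(\mathbf y)^{1-\lambda}e^{Q(\mathbf x,\mathbf y)},\qquad
Q=\frac{\lambda(1-\lambda)}2\sum_{j=1}^k\frac{|(y_j-x_j)-(y_{j-1}-x_{j-1})|^2}{t_j-t_{j-1}}.
\]
Order the variables as $x_k,x_{k-1},\dots,x_0$, and let $T$ be the Knothe--Rosenblatt map from $p$ to $q$. Take $\mathbf X\sim p$ and $\mathbf Y=T(\mathbf X)$. Then $Y_j$ is a function of $(X_j,\dots,X_k)$. Set
\[
w_i=\log\partial_iT_i(\mathbf X),\qquad\varphi(w)=\log\big(\lambda+(1-\lambda)e^w\big)-(1-\lambda)w .
\]
By \eqref{eq:cov} and the equation $q(T)=p\,e^{-\sum w_i}$, we have $\int h\ge\E\exp(Q+\sum_i\varphi(w_i))$. Jensen's inequality yields
\begin{equation}\label{eq:master}
\E\,Q(\mathbf X,\mathbf Y)+\sum_i\E\varphi(w_i)\le\tau\delta n .
\end{equation}
Now $\varphi(0)=\varphi'(0)=0$ and $\varphi''(w)\ge\lambda(1-\lambda)e^{-|w|}$, while $\lambda(1-\lambda)\ge\tau/2$. Hence $\varphi$ is convex and $\varphi(w)\ge\frac\tau6\min(w^2,|w|)$. In particular $\varphi\ge0$, and (a) follows from \eqref{eq:master}.

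For (b), take $k=0$. Then $\HH(g)-\HH(f)=\sum_{i=1}^n\E w_i$, so that \eqref{eq:master} and convexity give $\varphi\big((\HH(g)-\HH(f))/n\big)\le\tau\delta$. This proves the claim for $t=0$. For $t>0$, the Pr\'ekopa--Leindler inequality and the log-concavity of $\gamma_t$ show that $(f_t,g_t,h_t)$ satisfies \eqref{eq:PL}. The integrals are unchanged, so the case $t=0$ applies to this triple.
\end{proof}

\subsection{Log-concave functions}
A random vector is \emph{isotropic} if it has mean zero and covariance $\Id$. We use the following two theorems, valid for every isotropic log-concave $X$ in any dimension. The first is the Kannan--Lov\'asz--Simonovits inequality \cite[Theorem 1.1]{BKL}, whose proof builds on a criterion of Song and Zhang: there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:KLS}
\Var\phi(X)\le C_0\,\E|\nabla\phi(X)|^2\qquad\text{for all Lipschitz }\phi .
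\end{equation}
The second is the third moment bound of Letwin \cite{Letwin}, which also follows from \eqref{eq:KLS} with $4C_0$ in place of $8$:
\begin{equation}\label{eq:third}
\sum_{i,j}\big(\E[X^iX^j\,(X\cdot e)]\big)^2\le8\qquad\text{for every unit vector }e .
\end{equation}

We also need Eldan's stochastic localization \cite{Eldan}; see \cite{KLsurvey} for the facts recalled here. Let $X$ have a compactly supported log-concave density $f$, and let $W$ be an independent Brownian motion. Let $(\F_u)$ be the filtration generated by $\theta_u=uX+W_u$. The law $\mu_u$ of $X$ given $\F_u$ has density proportional to $e^{\theta_u\cdot x-u|x|^2/2}f(x)$. Its mean $m_u$ and its covariance $\Gamma_u$ satisfy $m_u\to X$ as $u\to\infty$, and
\begin{equation}\label{eq:SL}
\d m_u=\Gamma_u\,\d\beta_u,\qquad\d\Gamma_u^{ij}=\sum_lT^{ijl}_u\,\d\beta^l_u-(\Gamma_u^2)^{ij}\,\d u,\qquad\Gamma_u\le\Id/u .
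\end{equation}
Here $\beta$ is an $(\F_u)$-Brownian motion and $T_u$ is the tensor of centered third moments of $\mu_u$. By the Bakry--\'Emery criterion, for smooth positive $q$,
\begin{equation}\label{eq:BE}
\int q\log\frac{q}{\int q\,\d\mu_u}\,\d\mu_u\le\frac1{2u}\int\frac{|\nabla q|^2}{q}\,\d\mu_u .
\end{equation}

\section{Proof of Theorem \ref{thm:main}}

The proof has two parts. The first establishes two dimension-free estimates for a single log-concave function. The second combines them with the coupling of Proposition \ref{prop:coupling}.

\subsection{Part I: estimates for one log-concave function}
Throughout this part, $X$ is isotropic and has a compactly supported log-concave density $f$.

\vspace{2mm}
\noindent\textbf{Step 1. Large eigenvalues of the covariance process.}
Estimates of the following type were introduced by Guan \cite{Guan} and refined by Klartag and Lehec \cite{KLthin}. With \eqref{eq:third} available, there is a short proof that gives an exponential rate.

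\begin{lemma}\label{lem:eig}
For $0<u\le c$ we have $\E\tr(\Gamma_u-2\,\Id)_+\le n\,e^{-c/u}$.
\end{lemma}

\begin{proof}
Fix $p\ge1$, and let $F(x)=\log(1+e^{p(x-2)})$ and $\sigma(x)=(1+e^{-p(x-2)})^{-1}$. Then $F'=p\sigma$, $F''=p^2\sigma(1-\sigma)$ and $1-\sigma(x)\le e^{-(x-2)_+}$. Also $F\ge\sigma$ and $F(x)\ge(x-2)_+$. Since $\sigma$ is increasing, it follows that for $x\ge0$
\begin{equation}\label{eq:F}
x^2F''(x)+\int_0^xyF''(y)\,\d y\le Cp^2\sigma(x),\qquad x\sigma(x)\le4F(x).
\end{equation}
Write $F'[a,b]=\frac{F'(a)-F'(b)}{a-b}$, with $F'[a,a]=F''(a)$. We claim that
\begin{equation}\label{eq:divided}
ab\,F'[a,b]\le Cp^2\sigma(a)\qquad\text{for }0<b\le a .
\end{equation}
If $b\ge a/2$, the left-hand side is at most $2y^2F''(y)$ for some $y\in[b,a]$. If $b<a/2$, it is at most $2b\int_b^aF''\le2\int_0^ayF''(y)\,\d y$. In both cases \eqref{eq:F} applies.

Let $\kappa_1,\dots,\kappa_n$ be the eigenvalues of $\Gamma_u$, and work in a basis of eigenvectors. Put $\tilde T_{ijl}=T_u^{ijl}/\sqrt{\kappa_i\kappa_j\kappa_l}$. This tensor is symmetric, and \eqref{eq:third}, applied to the isotropic image of $\mu_u$, gives $\sum_{i,j}\tilde T_{ijl}^2\le8$ for each $l$. By It\^o's formula and \eqref{eq:SL}, the drift of $\tr F(\Gamma_u)$ equals
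\[
\frac12\sum_{i,j,l}\tilde T_{ijl}^2\,\kappa_l\,\kappa_i\kappa_jF'[\kappa_i,\kappa_j]-\sum_i\kappa_i^2F'(\kappa_i).
\]
Apply \eqref{eq:divided}, and then the second bound in \eqref{eq:F} at $x=\max(\kappa_i,\kappa_j,\kappa_l)$. The drift is then at most
\[
Cp^2\sum_{i,j,l}\tilde T_{ijl}^2\big(F(\kappa_i)+F(\kappa_j)+F(\kappa_l)\big)\le C_1p^2\tr F(\Gamma_u).
\]
Hence $e^{-C_1p^2u}\tr F(\Gamma_u)$ is a non-negative supermartingale, and $\E\tr F(\Gamma_u)\le n\,e^{-p+C_1p^2u}$. For $u\le1/(2C_1)$ we may choose $p=1/(2C_1u)$.
\end{proof}

\vspace{2mm}
\noindent\textbf{Step 2. An information inequality.}
Isotropic log-concave measures do not satisfy a uniform logarithmic Sobolev inequality. The next result is a substitute, with an additive error. It says that any observation of $X+\sqrt LG$ which reveals much about $X$ also reveals much about the noise. The proof combines the conservation of entropy of Chen and Eldan \cite{CE} with a splitting of $X$ similar to the one of Eldan and Lehec \cite{EL}.

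\begin{proposition}\label{prop:info}
Let $L\ge C$, and let $X'=X+\sqrt L\,G$ with $G$ independent of $X$. If $R$ is a random vector such that $X\to X'\to R$ is a Markov chain, then
\[
\II(X;R)\le C\,\II(X';R\,|\,X)+Cn\,e^{-cL}.
\]
\end{proposition}

\begin{proof}
The left-hand side is a supremum over finite quantizations of $R$, and quantizing can only decrease the right-hand side. So we may assume that $R$ takes finitely many values, each with positive probability.

Run stochastic localization with $W$ independent of $(X,X',R)$, and put $\Phi(u)=\II(X;R|\F_u)$. As $R$ and $\theta$ are conditionally independent given $X$, we have
\[
\Phi(0)-\Phi(u)=\II(X;\F_u)-\II(X;\F_u|R).
\]
The relation between mutual information and mean square error \cite{GSV}, applied to both terms, gives
\begin{equation}\label{eq:immse}
\Phi(0)-\Phi(u)=\frac12\int_0^u\E\big|\E[X-m_v\,|\,\F_v,R]\big|^2\,\d v .
\end{equation}
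For $u\le1/L$ we split
\[
X-m_u=\int_u^\infty\Gamma_v\,\d\beta_v=\Xi+\Xi',\qquad\Xi'=\int_u^{1/L}(\Gamma_v-2\,\Id)_+\,\d\beta_v .
\]
The integrand of $\Xi$ has operator norm at most $2$ for $v\le1/L$, and at most $1/v$ afterwards. Its quadratic variation is thus at most $(4/L+L)\,\Id\le2L\,\Id$, and $\E[e^{z\cdot\Xi}|\F_u]\le e^{L|z|^2}$. Since $\Xi$ is a function of the path $\theta$, (I1) and data processing give
\[
\E\big|\E[\Xi|\F_u,R]\big|^2\le4L\,\II(\Xi;R|\F_u)\le4L\,\II(X,\theta;R|\F_u)=4L\,\Phi(u).
\]
On the other hand, Lemma \ref{lem:eig} and the bound $\Gamma_v\le\Id/v$ give
\[
\E|\Xi'|^2\le\int_0^{1/L}\frac{n\,e^{-c/v}}{v}\,\d v\le Cn\,e^{-cL}.
\]
By \eqref{eq:immse}, we have $-\Phi'\le4L\Phi+Cne^{-cL}$ almost everywhere on $[0,1/L]$. Therefore
\[
\II(X;R)=\Phi(0)\le e^4\,\Phi(1/L)+Cn\,e^{-cL}.
\]

It remains to bound $\Phi(1/L)$. By the Markov property, $q_r(x)=\mathbb P(R=r|X=x)$ is the convolution of $y\mapsto\mathbb P(R=r|X'=y)$ with $\gamma_L$. So $q_r$ is smooth and positive, and
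\[
\frac{\nabla q_r(x)}{q_r(x)}=\frac{\E[G\,|\,X=x,R=r]}{\sqrt L}.
\]
Apply \eqref{eq:BE} to each $q_r$ with $u=1/L$, sum over $r$, and take expectations. Using (I1) conditionally on $X$, we get
\[
\Phi(1/L)\le\frac L2\,\E\sum_r\frac{|\nabla q_r(X)|^2}{q_r(X)}=\frac12\,\E\big|\E[G|X,R]\big|^2\le\II(G;R|X)=\II(X';R|X).\qedhere
\]
\end{proof}

\vspace{2mm}
\noindent\textbf{Step 3. The cost of Gaussian smoothing.}
The following bound has the right order for the cube when $s\le1$. It is essential for us that it is linear in $s$.

\begin{proposition}\label{prop:smooth}
For every $s>0$ we have $\HH(f_{s^2})-\HH(f)\le Cns$.
\end{proposition}

\begin{proof}
Let $V_t=-\log f_t$. This function is smooth, and $0\le\nabla^2V_t\le\Id/t$. With $Y\sim f_t$, set
\[
\JJ(t)=\E\,\Delta V_t(Y)\le n/t,\qquad\DD(t)=\|\nabla^2V_t(Y)\|^2\le n/t^2 .
\]
The classical identities along the heat flow are $\frac{\d}{\d t}\HH(f_t)=\frac12\JJ(t)$ and $\JJ'=-\DD$. Since $\JJ(\infty)=0$, it is enough to prove
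\begin{equation}\label{eq:Dbound}
\DD(t)\le Cn\,t^{-3/2}\qquad\text{for all }t>0
\end{equation}
and to integrate twice.

Consider the map $m(y)=\E[X|X+G=y]=y-\nabla V_1(y)$. Its differential $\nabla m(y)=\Cov(X|X+G=y)$ lies between $0$ and $\Id$. Put $M=\E\nabla m(X+G)$, so that $m(X+G)$ has mean zero and covariance $\Id-M$. By \eqref{eq:KLS}, the vector $X+G$ has Poincar\'e constant at most $C_0+1$. Hence $\Id-M\le(C_0+1)\,\E(\nabla m)^2\le(C_0+1)M$, that is,
\[
M\ge b\,\Id,\qquad b=(C_0+2)^{-1}.
\]
Let $a=b/4$, and define $\eta\in(0,1)$ by $(1-\eta)^{-3}=1+a$. We first prove \eqref{eq:Dbound} under the extra assumption
\begin{equation}\label{eq:good}
\DD(t')\le(1+a)\,\DD(t),\qquad\text{where }t'=(1-\eta)t .
\end{equation}

Let $Y'\sim f_{t'}$, $X^*\sim f$, $G$ and $G'$ be independent. Define
\[
Y=Y'+\sqrt{\eta t}\,G\sim f_t,\qquad Z=m(X^*+G),\qquad P=\nabla^2V_t(Y),\qquad\bar P=\E[P|Y'].
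\]
Differentiating $f_t=f_{t'}*\gamma_{\eta t}$ twice, we find
\[
P=\E[\nabla^2V_{t'}(Y')|Y]-\Cov(\nabla V_{t'}(Y')|Y)\le\E[\nabla^2V_{t'}(Y')|Y].
\]
As $P\ge0$, it follows that
\[
\DD(t)\le\E\tr\big(P\,\nabla^2V_{t'}(Y')\big)=\E\tr\big(\bar P\,\nabla^2V_{t'}(Y')\big)\le\|\bar P\|\,\DD(t')^{1/2}.
\]
Together with \eqref{eq:good}, this gives
\begin{equation}\label{eq:Pbar}
\DD(t)\le(1+a)\|\bar P\|^2,\qquad\|P-\bar P\|^2=\DD(t)-\|\bar P\|^2\le a\|\bar P\|^2 .
\end{equation}

We now estimate $\E[\nabla V_t(Y)\cdot Z]$ in two ways. By Jensen's inequality, $\E V_t(Z)\le\E V_t(X^*)\le\E V_t(Y)$. The convexity of $V_t$ and an integration by parts then give
\begin{equation}\label{eq:upperZ}
\E[\nabla V_t(Y)\cdot Z]\le\E[\nabla V_t(Y)\cdot Y]=n .
\end{equation}
For a lower bound, put $G_\rho=\rho G+\sqrt{1-\rho^2}\,G'$ and recall the Gaussian covariance formula
\[
\Cov(\phi(G),\psi(G))=\int_0^1\E[\nabla\phi(G)\cdot\nabla\psi(G_\rho)]\,\d\rho .
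\]
We apply it to each coordinate, conditionally on $(Y',X^*)$. The conditional means of $\nabla V_t(Y)$ and $Z$ are independent and centered, so they do not contribute. With $Q_\rho=\nabla m(X^*+G_\rho)$, and using $P\ge tP^2$, we obtain
\[
\E[\nabla V_t(Y)\cdot Z]=\sqrt{\eta t}\int_0^1\E\tr(PQ_\rho)\,\d\rho\ge\sqrt\eta\,t^{3/2}\int_0^1\|Q_\rho^{1/2}P\|^2\,\d\rho .
\]
The matrix $Q_\rho$ is independent of $\bar P$, has mean $M$, and is at most $\Id$. Hence, by \eqref{eq:Pbar},
\[
\|Q_\rho^{1/2}P\|\ge\|Q_\rho^{1/2}\bar P\|-\|P-\bar P\|\ge(\sqrt b-\sqrt a)\|\bar P\|\ge c\,\DD(t)^{1/2}.
\]
Comparing with \eqref{eq:upperZ} proves \eqref{eq:Dbound} whenever \eqref{eq:good} holds.

For general $t$, let $t_i=(1-\eta)^it$ and $\Psi_i=t_i^3\,\DD(t_i)$. Since $0\le\Psi_i\le nt_i\to0$, there is a first $i\ge0$ with $\Psi_{i+1}\le\Psi_i$. This inequality is precisely \eqref{eq:good} at time $t_i$. Therefore $t^3\DD(t)=\Psi_0\le\Psi_i\le Cn\,t_i^{3/2}\le Cn\,t^{3/2}$.
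\end{proof}

\subsection{Part II: the stability estimate}\

\vspace{2mm}
\noindent\textbf{Step 1. Reductions.}
Replace $f$ and $g$ by $\min(f,j)\mathbf 1_{\{|x|\le j\}}$ and $\min(g,j)\mathbf 1_{\{|x|\le j\}}$. This preserves \eqref{eq:PL} and log-concavity. For any $\delta'\in(\delta,1)$, the truncated functions satisfy \eqref{eq:deficit} with $\delta'$ once $j$ is large. Letting $j\to\infty$ and then $\delta'\to\delta$, we see that it suffices to treat bounded, compactly supported $f$ and $g$. We normalize them so that $\int f=\int g=1$. By Proposition \ref{prop:d}, our goal is then
\begin{equation}\label{eq:goal}
d(f,g)\le Cn\,\omega(\delta).
\end{equation}
In Steps 2 and 3 we assume that $f$ is log-concave; the case of $g$ is symmetric. After an affine change of variables we may assume that $f$ is isotropic.

\vspace{2mm}
\noindent\textbf{Step 2. The displacement carries little information.}

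\begin{proposition}\label{prop:forget}
Let $L\ge C$, $s>0$, and let $k\ge2$ be an integer. There is a coupling of $X\sim f$ and $\tilde Y\sim g_{s^2}$ such that
\[
\II(X;\tilde Y-X)\le Cn\Big(\frac{kL\delta}{s^2}+2^{-k}+e^{-cL}\Big).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:coupling}(a) with $t_j=2^{j-1}L$ for $1\le j\le k$. Put $e_j=\E|U_j-U_{j-1}|^2/t_j$, so that $\sum_je_j\le4\delta n$ by \eqref{eq:energy}. Take $G_1,\dots,G_k$ independent of each other and of the two chains, and define
\[
R_j=U_j+\frac s{\sqrt k}\,(G_{j+1}+\dots+G_k),\qquad0\le j\le k .
\]
Then $\tilde Y=X_0+R_0$ has density $g_{s^2}$, and we have to bound $\II(X_0;R_0)$.

Two properties of $R_j$ will be used. First, $R_j$ is a function of $(X_j,\dots,X_k)$ and of the independent noises. By the Markov property of $(X_j)$,
\begin{equation}\label{eq:markov}
(X_0,\dots,X_{j-1})\to X_j\to R_j\quad\text{is a Markov chain.}
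\end{equation}
Second, $R_{j-1}-R_j=(U_{j-1}-U_j)+sG_j/\sqrt k$, and $G_j$ is independent of $R_j$ and of the chains. By (I2),
\begin{equation}\label{eq:increment}
\II(X_{j-1};R_{j-1}\,|\,R_j,X_0)\le\frac{k\,t_je_j}{2s^2}\quad(2\le j\le k),\qquad\II(X_0;R_0\,|\,R_1)\le\frac{kLe_1}{2s^2}.
\end{equation}

Let $K_j=\II(X_j;R_j|X_0)$. By the chain rule and \eqref{eq:increment},
\[
K_{j-1}\le\II(X_{j-1};R_j|X_0)+\frac{k\,t_je_j}{2s^2}\qquad(2\le j\le k).
\]
For $j\ge2$, the increments $X_{j-1}-X_0$ and $X_j-X_{j-1}$ are independent Gaussians with the same covariance, and they are independent of $X_0$. So \eqref{eq:markov} and (I3), applied conditionally on $X_0$, give
\[
\II(X_{j-1};R_j|X_0)\le\tfrac12K_j .
\]
At the top level we use instead the bound $\II(X_{k-1};R_k|X_0)\le\II(X_{k-1};X_k|X_0)=\frac n2\log2$. We iterate from $j=k$ down to $j=2$. The factor $\frac12$ gained at each step compensates exactly for the growth of $t_j$, since $2^{-(j-2)}t_j=2L$. We obtain
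\[
K_1\le2^{-(k-2)}\,\frac n2\log2+\sum_{j=2}^k2^{-(j-2)}\,\frac{k\,t_je_j}{2s^2}\le2^{1-k}n+\frac{4kL\delta n}{s^2}.
\]
By \eqref{eq:markov} with $j=1$, Proposition \ref{prop:info} applies to $X_0\to X_1\to R_1$. It gives $\II(X_0;R_1)\le CK_1+Cne^{-cL}$. Finally, $\II(X_0;R_0)\le\II(X_0;R_1)+\II(X_0;R_0|R_1)$, and the last term is controlled by \eqref{eq:increment}.
\end{proof}

\vspace{2mm}
\noindent\textbf{Step 3. Conclusion when $f$ is log-concave.}
Choose $L=k$ to be an integer of order $C\log(e/\delta)$, large enough that $2^{-k}+e^{-cL}\le\delta$. We apply \eqref{eq:d-upper} twice. For the pair $(f,g_{s^2})$ we use the coupling of Proposition \ref{prop:forget}. For the pair $(g,g_{s^2})$ we use $(Y,Y+sG)$ with $G$ independent of $Y$, for which the information term vanishes. By the triangle inequality,
\[
d(f,g)\le Cn\Big(\frac{\delta\log^2(e/\delta)}{s^2}+\delta\Big)+\HH(g_{s^2})-\tfrac12\HH(f)-\tfrac12\HH(g).
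\]
Proposition \ref{prop:coupling}(b), at times $s^2$ and $0$, and Proposition \ref{prop:smooth} show that
\[
\HH(g_{s^2})-\tfrac12\HH(f)-\tfrac12\HH(g)\le\HH(f_{s^2})-\HH(f)+9\sqrt\delta\,n\le Cns+9\sqrt\delta\,n .
\]
Taking $s=\omega(\delta)$ yields \eqref{eq:goal}.

\vspace{2mm}
\noindent\textbf{Step 4. Conclusion when $h$ is log-concave.}
Let $\Omega$ be a ball containing the support of $g$, and define
\[
\bar g(y)=\mathbf 1_\Omega(y)\inf_{x:\,f(x)>0}\Big(\frac{h(\lambda x+(1-\lambda)y)}{f(x)^\lambda}\Big)^{1/(1-\lambda)}.
\]
This function is log-concave, being an infimum of log-concave functions. Moreover $\bar g\ge g$, and $(f,\bar g,h)$ satisfies \eqref{eq:PL}. By the Pr\'ekopa--Leindler inequality, $\alpha=\int\bar g$ satisfies $\alpha^{1-\lambda}\le e^{\tau\delta n}$, and so $1\le\alpha\le e^{\delta n}$. Let $\ell=\bar g/\alpha$, which is a compactly supported log-concave probability density.

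The triple $(f,\ell,h)$ satisfies \eqref{eq:PL} and \eqref{eq:deficit}. So does the triple $(g,\ell,\sqrt\alpha\,\ell)$ with weight $1/2$, because
\[
\sqrt\alpha\,\ell\Big(\frac{x+y}2\Big)\ge\sqrt{\bar g(x)\ell(y)}\ge\sqrt{g(x)\ell(y)}\qquad\text{and}\qquad\sqrt\alpha\le e^{\delta n/2}.
\]
In both triples one input is log-concave. Step 3 and the triangle inequality give $d(f,g)\le d(f,\ell)+d(\ell,g)\le Cn\,\omega(\delta)$. This completes the proof of Theorem \ref{thm:main}.\qed

\section{Proof of Theorems \ref{thm:sets} and \ref{thm:sharp}}

\subsection{Proof of Theorem \ref{thm:sets}}
In cases (i) and (ii), apply Theorem \ref{thm:main} to $f=\mathbf 1_A$, $g=\mathbf 1_B$ and $h=\mathbf 1_D$. Here $D$ is a measurable hull of $\lambda A+(1-\lambda)B$ in case (i), and its convex hull in case (ii). This gives the overlap bound.

For the covering statement, let $B'\subset B$ be measurable with $|B'|>e^{-\tau\delta n}$. Then $(\mathbf 1_A,\mathbf 1_{B'},\mathbf 1_D)$ satisfies the hypotheses of Theorem \ref{thm:main} with $2\delta$ in place of $\delta$. So some translate of $A$ covers a part of $B'$ of measure at least $e^{-Cn\omega(\delta)}$. We apply this repeatedly to the part of $B$ that is still uncovered. The process stops after at most $e^{Cn\omega(\delta)}$ steps.

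In case (iii), translate $A$ so that the origin is an interior point; this does not change $P_A$. There are bounded smooth open sets $B_j$ with $|B_j\triangle B|\to0$ and $P_A(B_j)\to P_A(B)$, by smooth approximation and Reshetnyak's continuity theorem \cite[Chapters 13 and 20]{Maggi}. After dilating them slightly, we may assume that $|B_j|=1$. For such sets, $|B_j+tA|=1+tP_A(B_j)+o(t)$ as $t\to0^+$; see \cite{CLL}. Hence
\[
|\lambda A+(1-\lambda)B_j|=1+\lambda\big(P_A(B_j)-n\big)+o(\lambda).
\]
For $j$ large and then $\lambda$ small, this is at most $e^{2\lambda\delta n}$. We apply Theorem \ref{thm:main} to $A$ and $B_j$, and let $j\to\infty$.\qed

\subsection{Counterexample construction}
We now prove Theorem \ref{thm:sharp}. The two sets will lie on opposite sides of a sphere. A short translation moves only a small part of one set across the sphere. A long translation pushes most of it out through the flat faces.

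It suffices to treat $n=2m$, since taking products with $[0,1]$ preserves volumes and overlaps and adds $1$ to $P_A(B)$. We put $\eta=c_1\sqrt\delta$, where $c_1$ is a small absolute constant. Taking $C$ large in the statement, we may assume that $m$ is large and that $\eta m\ge4\log m$.

\vspace{2mm}
\noindent\textbf{Step 1. An extremal family of convex bodies.}
By Kashin's theorem \cite{Kashin,AGM}, there are two orthonormal bases of $\R^m$ whose $2m$ vectors $u_i$ satisfy
\begin{equation}\label{eq:kashin}
\sum_{i=1}^{2m}|u_i\cdot x|\ge c\sqrt m\,|x|\qquad\forall\,x\in\R^m .
\end{equation}
For $r>0$ and $a\in[0,\infty)^{2m}$, let
\[
K(r,a)=\{x\in\R^m:|x|\le r,\ |u_i\cdot x|\le a_i\ \ \forall i\},\qquad\Phi(r)=\max_a\Big(\log|K(r,a)|-\sum_ia_i\Big).
\]
The maximum is attained, because one may restrict to $a_i\le r$. The function $\Phi$ is non-decreasing, and it is concave by the Brunn--Minkowski inequality. Suppose that a convex set $D$ lies in some ball of radius $r$ and has width at most $2b_i$ in each direction $u_i$. Then $\frac12(D-D)\subset K(r,b)$, and Brunn--Minkowski gives
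\begin{equation}\label{eq:extremal}
\log|D|\le\Phi(r)+\sum_ib_i .
\end{equation}

We next estimate the slope of $\Phi$. A ball of radius $r$ has volume at most $(5r/\sqrt m)^m$, so $\Phi(\rho\sqrt m)\le-4m$ for $\rho=e^{-4}/5$. Let $D_1,D_2$ be the centered unit cubes of the two bases. Averaging over translates, and using that the overlap of two symmetric convex bodies is largest when they are concentric, we get $|D_1\cap D_2|\ge1/|D_1+D_2|\ge5^{-m}$. Since $D_1\cap D_2=K(\sqrt m/2,(\frac12,\dots,\frac12))$, this gives $\Phi(\sqrt m/2)\ge-3m$. Moreover, by scaling, $\Phi(\vartheta r)\ge\Phi(r)+m\log\vartheta$ for $\vartheta\le1$. By concavity, the left derivative of $\Phi$ therefore satisfies
\begin{equation}\label{eq:slope}
2\sqrt m\le\Phi'(r)\le m/r\qquad\text{for }0<r\le\rho\sqrt m .
\end{equation}

The interval $[\frac\rho2\sqrt m,\rho\sqrt m]$ contains at least $c/\eta$ consecutive intervals of length $\eta\sqrt m$. By \eqref{eq:slope}, on one of them, say $[r,r']$, the slope of $\Phi$ decreases by at most $C\eta\sqrt m$. Hence, for all $\lambda\in(0,1)$,
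\begin{equation}\label{eq:flat}
\Phi(\lambda r+(1-\lambda)r')\le\lambda\Phi(r)+(1-\lambda)\Phi(r')+C\tau\eta^2m .
\end{equation}
Let $Q=K(r,a)$ and $Q'=K(r',a')$ be maximizers for $\Phi(r)$ and $\Phi(r')$. Put $\bar r=(r+r')/2$ and $Q''=K(\bar r,a')\subset Q'$. From \eqref{eq:extremal}, \eqref{eq:slope} and \eqref{eq:flat} we get $|Q''|\le e^{-\eta m}|Q'|$ and
\begin{equation}\label{eq:sums}
\begin{split}
|\lambda Q+(1-\lambda)Q'|&\le e^{C\tau\eta^2m}\,|Q|^\lambda|Q'|^{1-\lambda},\\
|\lambda Q+(1-\lambda)Q''|&\le e^{C\tau\eta^2m-(1-\lambda)\eta m}\,|Q|^\lambda|Q'|^{1-\lambda}.
\end{split}
\end{equation}

\vspace{2mm}
\noindent\textbf{Step 2. The two sets and their deficits.}
In $\R^n=\R^m\times\R^m$, define
\[
A_1=Q\times Q',\qquad B_1=Q'\times Q,\qquad B_0=Q''\times Q,\qquad B=B_1\setminus B_0,\qquad v=|Q||Q'| .
\]
Then $(1-e^{-\eta m})v\le|B|\le v$. Let $A\subset A_1$ be the dilate of $A_1$ with $|A|=|B|$. All our estimates are invariant under a common dilation of $A$ and $B$, so we need not normalize their volume.

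By \eqref{eq:sums},
\begin{equation}\label{eq:hull}
|\co(\lambda A+(1-\lambda)B)|\le|\lambda A_1+(1-\lambda)B_1|\le e^{C\tau\eta^2n}\,v .
\end{equation}
If $\tau\ge e^{-\eta m/2}$, then $\log(v/|B|)\le2e^{-\eta m}\le2\tau m^{-2}\le2\tau\eta^2$. In that case the right-hand side of \eqref{eq:hull} is at most $(1+\tau\delta)^n|B|$, provided that $c_1$ is small.

For the perimeter, recall that for a convex body $D$ one has
\[
|\lambda A_1+(1-\lambda)D|=(1-\lambda)^n|D|+\lambda(1-\lambda)^{n-1}P_{A_1}(D)+\dots,
\]
where the remaining terms are non-negative and of order $\lambda^2$. Taking $D=B_1$ and $\lambda\to0$ in \eqref{eq:hull} gives $P_{A_1}(B_1)\le(1+C\eta^2)nv$. Taking $D=B_0$ and $\lambda=1/n$, and using both bounds in \eqref{eq:sums}, gives $P_{A_1}(B_0)\le Cne^{-\eta m/2}v\le C\eta^2nv$. Since $A\subset A_1$ and $A_1$ is symmetric,
\[
P_A(B)\le P_{A_1}(B_1)+P_{A_1}(B_0)\le(1+C\eta^2)\,n|B|\le(1+\delta)\,n|B| .
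\]

\vspace{2mm}
\noindent\textbf{Step 3. Every translate has a small overlap.}
Let $S=Q'\setminus Q''$. For $(x,x')\in\R^m\times\R^m$ we have
\begin{equation}\label{eq:product}
|A\cap(B-(x,x'))|\le|Q\cap(S-x)|\cdot\min(|Q|,|Q'|).
\end{equation}
We distinguish two cases.

\vspace{1mm}
\noindent$\bullet$ \textbf{Case 1: $|x|\ge\eta^{2/3}\sqrt m$.}
The convex set $Q\cap(Q'-x)$, if non-empty, has width at most $a_i+a_i'-|u_i\cdot x|$ in the direction $u_i$. By \eqref{eq:extremal}, \eqref{eq:kashin} and the inequality $\Phi(r)\le\Phi(r')$,
\[
\log|Q\cap(Q'-x)|\le\Phi(r)+\frac12\sum_i(a_i+a_i')-\frac12\sum_i|u_i\cdot x|\le\frac12\log v-c\,\eta^{2/3}m .
\]

\vspace{1mm}
\noindent$\bullet$ \textbf{Case 2: $|x|<\eta^{2/3}\sqrt m$.}
If $y\in Q\cap(S-x)$, then $|y|\le r$ and $|y+x|>\bar r$. In particular $x\ne0$ and, for $c_1$ small,
\[
2\,y\cdot x\ge\bar r^2-r^2-|x|^2\ge\frac\rho2\,\eta m-\eta^{4/3}m\ge\frac\rho4\,\eta m .
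\]
So $y$ belongs to the convex set $\{y\in Q:y\cdot x\ge t|x|\}$, where $t=\frac\rho8\eta^{1/3}\sqrt m<r$. This set lies in a ball of radius $\sqrt{r^2-t^2}\le r-t^2/(2r)$. By \eqref{eq:extremal} and \eqref{eq:slope},
\[
|Q\cap(S-x)|\le e^{\Phi(r-t^2/(2r))-\Phi(r)}\,|Q|\le e^{-c\eta^{2/3}m}\,|Q| .
\]

In both cases the right-hand side of \eqref{eq:product} is at most $e^{-c\eta^{2/3}m}v\le2e^{-c\eta^{2/3}m}|B|$. Since $\eta^{2/3}m\ge m^{1/3}$ is large, the factor $2$ can be absorbed, and we conclude that
\[
\sup_{z\in\R^n}|A\cap(B+z)|\le e^{-c\,\delta^{1/3}n}\,|B| .
\]
This proves Theorem \ref{thm:sharp}.\qed

\end{document}
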